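\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\St}{\operatorname{St}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\gc}[2]{[\![#1,#2]\!]}

\begin{document}
\title{On conjugacy and lifting of embeddings into ultraproducts}
\author{Claude}
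\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable non amenable II$_1$ factor $N$ which embeds uniquely, up to unitary conjugacy, into the ultrapower of every existentially closed II$_1$ factor. Among Connes embeddable algebras such uniqueness characterizes amenability. Moreover, every embedding of $N$ into an ultraproduct of finite factors lifts to embeddings into amplifications of these factors. Both results come from a perturbation theorem for approximate representations of Steinberg groups, valid in all finite factors.
\end{abstract}
\maketitle

\section{Statements of main results}

An amenable separable tracial von Neumann algebra embeds uniquely, up to unitary conjugacy, into any ultraproduct of II$_1$ factors. Jung \cite{Jung} proved the converse for embeddings into $\cR^\cU$, where $\cR$ is the hyperfinite II$_1$ factor. Popa \cite{Popa} asked about the size of the space of conjugacy classes of embeddings into a general ultraproduct. Atkinson and Kunnawalkam Elayavalli \cite{AK} answered this for Connes embeddable algebras; in particular, if there is a single class, the algebra is amenable. We show that this fails without Connes embeddability. Throughout, $\cU$ is a free ultrafilter on $\N$.

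\subsection*{A non amenable factor with a unique embedding}
Gao, Kunnawalkam Elayavalli, Patchell and Tan \cite{GKPT} used iterated HNN extensions to build a non separable existentially closed factor into which every separable algebra embeds uniquely up to conjugacy. They observed that, by \cite{AK}, such a factor is never an ultraproduct. The difficulty is that an HNN extension conjugates exact copies of an algebra, whereas an embedding into an ultraproduct only provides approximate copies. Our first result overcomes this for one explicit group factor, $N=L(\cG)$, defined in Section \ref{group}.

\begin{main}\label{A}
The separable II$_1$ factor $N$ is non amenable. For every existentially closed II$_1$ factor $M$, it embeds into $M^\cU$, and any two embeddings $N\to M^\cU$ are unitarily conjugate.
\end{main}

In the terminology of \cite{AGK}, $(N,M)$ is a \emph{Jung pair}. To our knowledge, all previous Jung pairs had amenable first entry; the non embeddable examples in \cite{AGK} concern conjugacy by arbitrary automorphisms of the ultrapower. We do not decide whether a non amenable factor can form a Jung pair with itself.

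\subsection*{Lifting embeddings}
The reason for Theorem \ref{A} is that approximate copies of $N$ are close to exact ones, whatever the ambient factor. For a finite factor $M$, we view $M$ and its amplifications as corners of $M^\infty=M\bar\otimes B(\ell^2)$.

\begin{main}\label{B}
Let $(M_\nu)$ be finite factors and $\alpha:N\to\prod_\cU M_\nu$ an embedding. For $\cU$-almost every $\nu$ there is an embedding $\alpha_\nu:N\to p_\nu M_\nu^\infty p_\nu$ such that
\[\lim_{\nu\to\cU}\|\alpha_\nu(x)-x_\nu\|_2=0\qquad\text{whenever }\alpha(x)=(x_\nu)_\nu.\]
In particular $\Tr(p_\nu)\to1$. If the $M_\nu$ are separable and McDuff, the $\alpha_\nu$ can be taken to be unital embeddings into $M_\nu$.
\end{main}

\begin{mcor}\label{Cor}
\begin{enumerate}
\item Every embedding $N\to N^\cU$ lifts to a sequence of embeddings $N\to N$.
\item The weak$^*$ and Wasserstein topologies on non commutative laws agree at the law of any finite self-adjoint generating tuple of $N$.
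\item $N$ embeds into every existentially closed II$_1$ factor, and into no ultraproduct of finite factors with Haagerup's property.
\end{enumerate}
\end{mcor}

For Connes embeddable algebras, each of (1) and (2) forces amenability, by \cite[Theorem 2.4]{AK} and \cite[Proposition 5.26]{GJNS} respectively. By (3), $\cG$ is not hyperlinear. The first such groups were found by Alekseev, Liu and Thom \cite{ALT}, through a study of property (T) commutants in matrix ultraproducts. Our proof is independent of theirs, and of the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}.

\subsection*{Perturbing approximate representations}
An \emph{$\eta$-representation} of a finitely presented group in $M$ assigns unitaries of $M$ to the generators so that every relator is within $\eta$ of $1$ in $2$-norm. Our main technical result, Theorem \ref{stab}, is a relative form of flexible stability \cite{BL} which holds uniformly over all finite factors. It has the following consequence.

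\begin{main}\label{D}
Every finitely presented group $\Gamma$ embeds into a finitely presented property (T) group $G$ for which there are $K,c>0$ as follows. If $\pi$ is an $\eta$-representation of $G$ in a finite factor $M$, there is a representation $\sigma:\Gamma\to U(pM^\infty p)$ with $\|p-1\|_2\le K\eta^c$ and $\|\sigma(x)-\pi(x)\|_2\le K\eta^c$ for all generators $x$ of $\Gamma$.
\end{main}

Here the generators of $\Gamma$ are included among those of $G$.

We outline the method. For suitable rings $R$, the Steinberg group $G=\St_{2n}(R)$ contains $q^m$ commuting copies of itself, indexed by a cube $\{1,\dots,q\}^m$. The diagonal copies over product subsets of the cube satisfy their relations at a cost $C^m$, where $C$ does not depend on $q$. A low degree test extends these relations to arbitrary subsets. A parallel repetition argument then shows that one of the copies is close to an approximate representation with error $O(q^{-m/4})$. For suitable $q$ and $m$ this is much smaller than the original error. On a large subgroup the copy is conjugate to the original, so the process can be iterated and converges.

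Alternating a low degree test with parallel repetition is the strategy of \cite{MIP}. Proposition \ref{multi} is a variant of the tensor code test of Ji, Natarajan, Vidick, Wright and Yuen \cite{tensor}, whose scheme of self-improvement and pasting we follow; see \cite{CVY} for its reading as group stability. We can afford a loss $C^m$, which allows a short proof. Proposition \ref{rep} is in the spirit of the analytic approach to parallel repetition \cite{DS}. Elementary groups over the Leavitt algebra also occur in OpenAI's construction of a non sofic group, discussed in \cite{ALT}.

\section{Preliminaries}

\subsection{Notation and background}
Let $M$ be a finite factor, possibly a matrix algebra. The trace $\Tr$ on $M^\infty$ extends $\tau$ and defines $\|\cdot\|_2$, and $1$ denotes the unit of $M$. We write $[x,y]=xy-yx$ and $\gc gh=ghg^{-1}h^{-1}$, and $\E$ for uniform averages. The letters $C,c$ denote positive absolute constants, which may change from line to line.

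Let $a$ be normal, $P\ge0$ of finite trace, $e$ a finite projection and $\lambda_0\in[1/3,2/3]$. Then
\begin{gather}
\|[f(a),x]\|_2\le\operatorname{Lip}(f)\|[a,x]\|_2,\label{lip}\\
\int_0^\infty\|[1_{(\lambda,\infty)}(P),x]\|_2^2\,d\lambda\le\|[P,x]\|_2\|x\|_2,\label{coarea}\\
\|1_{(\lambda_0,\infty)}(P)-e\|_2\le3\|P-e\|_2.\label{cut}
\end{gather}
These follow by integrating scalar inequalities against the joint spectral measure of left and right multiplication, as in \cite[Section I]{Connes}.

A factor $M$ is \emph{existentially closed} (e.c.) if each tracial extension of $M$ embeds into some ultrapower of $M$, extending the diagonal embedding. Separable e.c.\ factors are McDuff, and each separable subset of an e.c.\ factor lies in a separable e.c.\ subfactor \cite{FGHS}.

\subsection{Finite abelian groups}
A \emph{POVM} is a finite family of positive elements of $M$ with sum $1$. By de la Salle \cite[Theorem 1.2]{dlS}, if $\sum\tau(H_\chi^2)>1-\eps$, there is a POVM $(G_\chi)$ of projections in $M$ with $\sum\|H_\chi-G_\chi\|_2^2<9\eps$.

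Let $Z$ be a finite vector space over $\F_2$. For a POVM indexed by characters of $Z$, put $\widehat H(s)=\sum\chi(s)H_\chi$. An \emph{$\eps$-homomorphism} is a map $\psi:Z\to U(M)$ with $\|\psi(s)\psi(t)-\psi(s+t)\|_2\le\eps$ for all $s,t$. The following is standard; the averaging in (2) is that of \cite{GH}.

\begin{lem}\label{abelian}
Let $0<\eps\le1$.
\begin{enumerate}
\item If $\sum\tau(H_\chi^2)\ge1-\eps$, then $\widehat H$ is uniformly within $5\sqrt\eps$ of a homomorphism $Z\to U(M)$.
\item Every $\eps$-homomorphism is uniformly within $9\sqrt\eps$ of a homomorphism.
\item Two $\eps$-homomorphisms on $(\F_2^q)^{\otimes m}$ which are within $\eps$ on all pure tensors are uniformly within $40\cdot2^m\sqrt\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose projections with $\sum\|H_\chi-G_\chi\|_2^2\le10\eps$. Then $\sum\tau(H_\chi G_\chi)\ge1-6\eps$. The numbers $\tau(H_\chi G_{\chi'})$ form a probability distribution, so $\|\widehat G(s)-\widehat H(s)\|_2^2\le2-2\tau(\widehat G(s)\widehat H(s))\le24\eps$.

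(2) The function $s\mapsto\E_t\,\psi(s+t)\psi(t)^*$ is positive definite and within $\eps$ of $\psi$. It equals $\widehat H$ for a POVM with $\sum\tau(H_\chi^2)=\E_s\|\widehat H(s)\|_2^2\ge1-2\eps$. Apply (1).

(3) By (2), replace the maps by homomorphisms $\widehat G,\widehat G'$. Then $\|\widehat G(t)-\widehat G'(t)\|_2^2=4\sum_{\chi(t)\ne\chi'(t)}\tau(G_\chi G'_{\chi'})$. A nonzero multilinear form in $m$ variables is nonzero with probability at least $2^{-m}$. So this quantity is at most $2^m$ times its average over $t=v_1\otimes\dots\otimes v_m$.
\end{proof}

\subsection{Steinberg groups}
All rings are unital $\F_2$-algebras. The Leavitt algebra $\LL$ has generators $s_0,s_1,s_0^*,s_1^*$ and relations $s_i^*s_j=\delta_{ij}$ and $s_0s_0^*+s_1s_1^*=1$. It is central simple and carries an involution \cite{AAS}. The elements $v_p=s_1^{p-1}s_0$, $p\ge1$, satisfy $v_p^*v_{p'}=\delta_{pp'}$. For each $q$ there are $t_1,\dots,t_q$ with $t_i^*t_j=\delta_{ij}$ and $\sum t_it_i^*=1$, namely $v_1,\dots,v_{q-1},s_1^{q-1}$. In particular $\LL\cong\mathbb M_2(\LL)$. A $2\times2$ matrix with one nonzero entry is a sum of two units, so \emph{each element of $\LL$ is a sum of at most eight units}.

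For $n\ge3$, the Steinberg group $\St_n(R)$ has generators $x_{ij}(r)$, with $i\ne j$ and $r\in R$, and relations
\begin{equation}\label{st}
\begin{gathered}
x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad \gc{x_{ij}(r)}{x_{kl}(r')}=1\quad(j\ne k,\ i\ne l),\\
\gc{x_{ij}(r)}{x_{jl}(r')}=x_{il}(rr')\quad(i\ne l).
\end{gathered}
\end{equation}
It maps onto the group $\EL_n(R)$ generated by elementary matrices. It is finitely presented if $R$ is and $n\ge4$ \cite{KM}. It has property (T) if $R$ is finitely generated \cite{EJ}.

We use two consequences of \eqref{st}. First, a word whose indices lie in a set $I$ acts by conjugation, through its matrix, on the column $\{x_{ij}(r)\}_{i\in I}$ and the row $\{x_{ji}(r)\}_{i\in I}$, for each $j\notin I$. Second, $\St_n(R)^P$, for $P$ finite, is presented by one copy of \eqref{st} for each $p\in P$, together with
\begin{equation}\label{prod}
\gc{x^{(p)}_{ij}(r)}{x^{(p')}_{kl}(r')}=1\qquad(p\ne p',\ (k,l)\ne(j,i)).
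\end{equation}
The omitted case follows by writing $x_{ji}(r')=\gc{x_{jl}(r')}{x_{li}(1)}$.

If $s,s^*\in R$ satisfy $s^*s=1$, define in $\St_{2n}(R)$
\[W(s)=\prod_{i\le n}x_{i,i+n}(s)\,x_{i+n,i}(s^*)\,x_{i,i+n}(s),\qquad T(s)=W(s)W(1).\]
The $i$-th factor of $W(s)$ sends the column $(0,r)$ to $(sr,0)$ and the row $(0,r)$ to $(rs^*,0)$, while $W(1)$ exchanges the two blocks of indices. Hence
\begin{equation}\label{conj}
T(s)\,x_{ij}(r)\,T(s)^{-1}=x_{ij}(srs^*)\qquad(i,j\le n).
\end{equation}
The derivation uses \eqref{st} and $s^*s=1$ a number of times depending only on $n$.

For an idempotent $e\in\LL$, let $\delta_e:\St_n(A)\to\St_{2n}(A\otimes\LL)$ send $x_{ij}(a)$ to $x_{ij}(a\otimes e)$. If $e,e'$ are orthogonal, then by \eqref{prod} the images of $\delta_e$ and $\delta_{e'}$ commute, and $\delta_{e+e'}(g)=\delta_e(g)\delta_{e'}(g)$. By \eqref{conj}, $T(s)$ conjugates $\delta_e$ to $\delta_{ses^*}$ whenever $s\in\LL$ and $s^*s=1$.

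\begin{lem}\label{char}
\begin{enumerate}
\item The map $\delta_1$ induces an embedding of $\EL_n(A)$ into $\St_{2n}(A\otimes\LL)$.
\item Let $A$ be simple, $n\ge5$, and $\sigma:\St_{2n}(A\otimes\LL)\to U(M)$ a homomorphism. Then $\tau\circ\sigma$ takes a single value $\lambda\in[0,1]$ on $\EL_{n-2}(A)\setminus\{1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $g$ has trivial matrix, then $\delta_1(g)$ centralizes the last row and column, so it is central. Hence $\delta_1(g)=\delta_{s_0s_0^*}(g)\delta_{s_1s_1^*}(g)=\delta_1(g)^2$, and $\delta_1(g)=1$. Injectivity is seen on matrices.

(2) Put $e_p=v_pv_p^*$. Let $P_1,\dots,P_r$ be disjoint nonempty finite sets of indices, and let $p_0$ lie in none of them. Write $\sum_{p\in P_a}e_p=w_aw_a^*$ with $w_a^*w_a=1$. Then $s=\sum_aw_av_a^*+v_{p_0}(s_1^*)^r$ satisfies $s^*s=1$ and $se_as^*=w_aw_a^*$.

Fix $g\in\St_n(A)$ and put $y_p=\sigma(\delta_{e_p}(g))$. These unitaries commute. By the above, the joint distribution of the products $\prod_{p\in P_a}y_p$ is that of $y_1,\dots,y_r$. So the Ces\`aro means of $(y_p)$ converge in $2$-norm to a normal element $z_g$, which commutes with every $\sigma(\delta_{e_p}(\St_n(A)))$. For $a,b\ge1$,
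\[\tau(z_g^az_g^{*b})=\tau\big(y_1\cdots y_a(y_{a+1}\cdots y_{a+b})^*\big)=\tau(y_1y_2^*).\]
Thus $\|z_g^2-z_g\|_2=0$, and $z_g$ is a projection. Also $\tau(y_pz_g)=\tau(y_1y_2)=\tau(y_1)=\tau(z_g)$, so $y_pz_g=z_g$. It follows that $z_g\le z_{g'}$ whenever $g'$ lies in the normal closure of $g$.

Suppose $g\in\St_{n-2}(A)$ has nontrivial matrix. Some $\gc g{x_{i,n-1}(1)}$ is a nonzero column. Its commutator with a suitable $x_{nj}(1)$ is $x_{n,n-1}(r)$ with $r\neq0$. As $A$ is simple, $g$ normally generates $\St_n(A)$. So $z_g$, and with it $\tau(\sigma(\delta_1(g)))=\tau(y_1)=\tau(z_g)$, is the same for all such $g$.
\end{proof}

\subsection{The group}\label{group}
Thompson's group $\mathbf F$ acts on the set $\mathbb D$ of dyadic rationals in $(0,1)$. Let $B=\LL^{\otimes\mathbb D}\rtimes\mathbf F$ be the algebraic crossed product, a ring analogue of the twisted Brin--Thompson groups \cite{BZ}.

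\begin{lem}\label{ringB}
The algebra $B$ is finitely presented, central simple, and generated by finitely many units. There is a unital embedding $B^{\otimes\infty}\to B$.
\end{lem}

\begin{proof}
The group $\mathbf F$ is finitely presented. It is transitive on points and on two-element subsets of $\mathbb D$, with finitely generated point stabilizers \cite{CFP}. So $B$ is presented by $\mathbf F$ and $\LL$, subject to $\LL$ commuting with the generators of one stabilizer and with one translate of $\LL$.

The algebra $D=\LL^{\otimes\mathbb D}$ is central simple. If $\sum d_gg$ commutes with $D$, then $dd_g=d_g\,g(d)$ for all $d\in D$. For $g\ne1$, take $d$ nonscalar and supported at a point $x$ such that $x\ne gx$ both lie outside the support of $d_g$. This gives $d_g=0$, so the commutant of $D$ is $\F_2$. In a nonzero ideal, choose a nonzero element with fewest terms. By simplicity of $D$ we may assume $d_1=1$. Its commutators with $D$ have fewer terms, so they vanish, and the element is $1$.

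Finally, the copies of $B$ supported on the intervals $(2^{-j-1},2^{-j})$ commute, and $B^{\otimes\infty}$ is simple.
\end{proof}

We define
\[\cG=\bigcup_{\ell,d}\EL_\ell(B^{\otimes d}),\qquad N=L(\cG).\]
Permuting indices shows that $\cG$ is ICC. The elements $x_{p,p+1}(1)$ and $x_{p+1,p+2}(1)$ give non commuting central sequences, so $N$ is McDuff. It is non amenable because $\EL_3(B)$ is an infinite group with property (T).

\begin{lem}\label{fold}
For $\ell\ge3$ and $d\ge1$, there is an embedding $\cG\to\EL_{\ell+1}(B^{\otimes(d+1)})$ which is the identity on $\EL_\ell(B^{\otimes d})$.
\end{lem}

\begin{proof}
First embed $B^{\otimes d}\otimes B^{\otimes\infty}$ into $B^{\otimes d}\otimes B$. Let $S_i$ be the $i$-th standard column of length $\ell+1$ if $i\le\ell$, and the last standard column multiplied by $v_i$ if $i>\ell$. Since $S_i^*S_j=\delta_{ij}$, the map $1+(r_{ij})\mapsto1+\sum S_ir_{ij}S_j^*$ is an injective homomorphism. The $x_{ij}(r)$ with $\min(i,j)\le\ell$ generate $\cG$, and they are sent to elementary matrices.
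\end{proof}

\section{Proof of main results}

\subsection{Perturbing multilinear families}

\begin{prop}\label{multi}
There are absolute constants $C,c>0$ such that for every $q$ there is $K$ with the following property. Let $V=\F_2^q$, $0<\eta\le1$ and $X:V^m\to U(M)$. Assume that $\|[X(v),X(v')]\|_2\le\eta$ for all $v,v'$, and that $X$ is an $\eta$-homomorphism in each coordinate separately. Then there is a homomorphism $\varphi:V^{\otimes m}\to U(M)$ with
\[\|\varphi(v_1\otimes\dots\otimes v_m)-X(v)\|_2\le KC^m\eta^c\qquad\text{for all }v\in V^m.\]
\end{prop}

\begin{proof}
We have $\|X(v)^2-1\|_2\le2\eta$. After enlarging $\eta$ by an absolute factor, we may assume that each $X(v)$ is self-adjoint. Call a quantity \emph{small} if it is at most $KC^m\eta^c$, with constants independent of the index $\ell$ below. Put $D=4^{m+1}$ and $\theta=\eta^{1/4}$.

Fix $0\le\ell\le m$ and a \emph{tail} $u\in V^{m-\ell}$. For $v\in V^\ell$, write $X(v)$ for $X(v,u)$, and write $v$ also for the corresponding pure tensor in $T=V^{\otimes\ell}$. For $g\in T^*$, let
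\[P_g(v)=\tfrac12\big(1+(-1)^{g(v)}X(v)\big),\qquad Q_g(v)=1-P_g(v).\]
For a POVM $H$ indexed by $T^*\cup\{\perp\}$, define
\[I(H)=\E_v\sum_{g\in T^*}\tau(H_gQ_g(v)),\qquad\cost(H)=\tau(H_\perp)+D\,I(H).\]
Let $\kappa_\ell$ be the maximum over all tails of the infimum of the cost. The spectral projections of $X(u)$ show that $\kappa_0=0$. We will prove that $\kappa_{\ell+1}-2\kappa_\ell$ is bounded above by a small quantity.

By weak compactness there is a POVM $H$ minimizing $\cost(H)+\theta\sum_\gamma\|H_\gamma\|_2^2$, where $\gamma$ runs over $T^*\cup\{\perp\}$. The last sum lies in $[0,1]$, so $\cost(H)\le\kappa_\ell+\theta$. Write $I=I(H)$.

\begin{claim}\label{c1}
$I\le\theta+2D\eta$.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
Let $\xi=(H_g^{1/2})_g\in\bigoplus_{g\in T^*}L^2(M)$. Let $Y(v)$, $P(v)$, $Q(v)$ act on the $g$-th summand as left multiplication by $(-1)^{g(v)}X(v)$, $P_g(v)$, $Q_g(v)$. Then $I=\E_v\|Q(v)\xi\|^2$. Put $I'=\E_{v,v'}\|Q(v')Q(v)\xi\|^2$. Both $\xi$ and $Q(v)\xi$ are vectors $(\zeta_g)$ with $\sum\zeta_g\zeta_g^*\le1$. For such a vector, $\|(\pm x\zeta_g)_g\|\le\|x\|_2$ for any $x\in M$ and any signs.

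Given $v,v'$, consider the $2^\ell$ tuples $x$ with $x_j\in\{v_j',v_j+v_j'\}$. Each is uniformly distributed when $v'$ is. In a suitable order,
\begin{equation}\label{decode}
\Big\|X(v)-\prod_xX(x)\Big\|_2\le2^\ell\eta.
\end{equation}
Since $g(v)=\sum_xg(x)$, this gives
\[2\|Q(v)\xi\|=\|(1-Y(v))Q(v)\xi\|\le2\sum_x\|Q(x)Q(v)\xi\|+2^\ell\eta.\]
Squaring and averaging, $I\le2\cdot4^\ell I'+4^\ell\eta^2$. Hence $DI'\ge2I-D\eta$.

Now let $H'_g=\E_vP_g(v)H_gP_g(v)$. These have sum at most $1$; let $H'_\perp$ be the remainder. Then $\tau(H'_\perp)=\tau(H_\perp)+I$, and
\[I(H')=\E\|Q(v')P(v)\xi\|^2\le\E\|P(v)Q(v')\xi\|^2+\eta=I-I'+\eta.\]
Minimality gives $0\le I-DI'+D\eta+\theta\le-I+2D\eta+\theta$.
\end{proof}

\begin{claim}\label{c2}
For every self-adjoint contraction $y\in M$,
\[\sum_\gamma\|[y,H_\gamma]\|_2^2\le4D\theta^{-1}\,\E_v\|[y,X(v)]\|_2.\]
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
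Put $U=e^{iy}$ and $\beta=\E_v\|[y,X(v)]\|_2$. As $\sum_g(-1)^{g(v)}H_g$ is a contraction, \eqref{lip} gives $I(UHU^*)\le I+\beta/2$. So replacing $H$ by $\frac12(H+UHU^*)$ changes the minimized functional by at most $\frac14D\beta-\frac14\theta\sum_\gamma\|[U,H_\gamma]\|_2^2$. This must be nonnegative. Finally, $y$ is a $2$-Lipschitz function of $U$.
\end{proof}

\begin{claim}\label{c3}
$1-\sum_\gamma\|H_\gamma\|_2^2$ is small.
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
With $F=1-H_\perp$, this quantity equals $\sum_{g\ne g'}\tau(H_gH_{g'})+2\tau(F(1-F))$. For fixed $v$, let $H^\epsilon=\sum_{g(v)=\epsilon}H_g$ and $P_\pm=\frac12(1\pm X(v))$. Inserting $P_++P_-$ gives
\[\tau(H^0H^1)=\|(H^0)^{1/2}(H^1)^{1/2}\|_2^2\le2\tau(H^0P_-)+2\tau(H^1P_+).\]
Distinct $g,g'$ differ on $v$ with probability at least $2^{-\ell}$. So the first sum is at most $2^{\ell+2}I$.

For the second term, let $f(t)=\min(\sqrt2,t^{-1/2})$ and $H^\sharp_g=f(F)H_gf(F)$. These have sum $\min(2F,1)$. Moreover,
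\[I(H^\sharp)=\E_v\|Q(v)f(F)\xi\|^2\le4I+\E_v\|[X(v),f(F)]\|_2^2.\]
This is small by Claim \ref{c1}, by Claim \ref{c2} with $y=X(v)$, and by \eqref{lip}. Minimality now gives $\tau(F(1-F))\le\tau(\min(F,1-F))\le DI(H^\sharp)+\theta$.
\end{proof}

Regard the outcomes as characters of $Z=T\times\F_2$, so that $\widehat H(t,\epsilon)=\sum_g(-1)^{g(t)}H_g+(-1)^\epsilon H_\perp$. By Claim \ref{c3} and Lemma \ref{abelian}(1), there is a homomorphism $\varphi:Z\to U(M)$ at small uniform distance from $\widehat H$. Put $p=\frac12(1+\varphi(0,1))$. Then $p$ is close to $F$, and $\varphi(v,0)p$ is close to $\sum_g(-1)^{g(v)}H_g$. With Claim \ref{c1} we obtain
\begin{equation}\label{flag}
\tau(1-p)\le\kappa_\ell+\text{small},\qquad\E_v\|(X(v)-\varphi(v,0))p\|_2^2\ \text{ is small}.
\end{equation}

We turn to the inductive step. Fix $u\in V^{m-\ell-1}$. For $a\in V$, let $H^a,\varphi_a,p_a$ correspond to the tail $(a,u)$. By Claim \ref{c2} and Parseval's identity,
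\[\E_s\|[X(v,a',u),\widehat{H^a}(s)]\|_2^2\le4D\eta/\theta\qquad\text{for all }v,a'.\]
Apply Claim \ref{c2} again, to $H^{a'}$ with $y=\widehat{H^a}(s)$. This gives
\[\E_{s,s'}\|[\widehat{H^a}(s),\widehat{H^{a'}}(s')]\|_2^2\le4D\theta^{-1}(4D\eta/\theta)^{1/2}=8D^{3/2}\eta^{1/8}.\]
So $\varphi_a$ and $\varphi_{a'}$ commute on average up to a small error. They then do so uniformly, because each element of $Z$ is a sum of two uniformly distributed elements. Apply Lemma \ref{abelian}(2) to the map $(s_a)\mapsto\prod_a\varphi_a(s_a)$ on $Z^V$. After a small perturbation, which preserves \eqref{flag}, we may assume that the $\varphi_a$ commute exactly.

Let $\omega$ be a minimal projection of the algebra they generate. On $\omega$, each $\varphi_a(\cdot,0)$ is given by some $g_a\in T^*$. Call $a$ \emph{active} if $\omega\le p_a$. If the active vectors span $V$, choose a basis $a_1,\dots,a_q$ among them, and assign to $\omega$ the form $g_\omega$ on $T\otimes V$ with $g_\omega(t\otimes a_i)=g_{a_i}(t)$. Otherwise assign $\perp$ to $\omega$. This defines a POVM $\widetilde H$ at level $\ell+1$.

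If $\omega$ is assigned $\perp$, at least half of the vectors are inactive. So $\tau(\widetilde H_\perp)\le2\max_a\tau(1-p_a)\le2\kappa_\ell+\text{small}$.

Next, let $E$ be the sum of those $\omega$ for which a given basis was chosen. If $a=\sum_{i\in J}a_i$, then $X(v,a,u)$ is within $q\eta$ of $\prod_{i\in J}X(v,a_i,u)$. By \eqref{flag}, on average over $v$, we may replace $X(v,a_i,u)E$ by $\varphi_{a_i}(v,0)E=E\varphi_{a_i}(v,0)$, one factor at a time. So $X(v,a,u)E$ is close on average to $\sum_{\omega\le E}(-1)^{g_\omega(v\otimes a)}\omega$. The number of bases depends only on $q$, so $I(\widetilde H)$ is small.

Thus $\kappa_{\ell+1}\le2\kappa_\ell+\text{small}$, and therefore $\kappa_m$ is small. For $\ell=m$, \eqref{flag} now says that $\E_v\|X(v)-\varphi(v,0)\|_2^2$ is small. By \eqref{decode}, the same holds for each individual $v$, at the expense of a factor $C^m$.
\end{proof}

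\subsection{Parallel repetition}
The point of the next result is that the first error bound does not involve $\eps$. We write $g^{(i)}$ for the tuple with $g$ in position $i$ and $1$ elsewhere.

\begin{prop}\label{rep}
Let $\Omega$ be a finite symmetric subset of a group, with $1\in\Omega$. There is $K$ with the following property. Suppose that $w:(\Omega\Omega)^k\to U(M)$ satisfies $\|w(bh)-w(b)w(h)\|_2\le\eps$ for all $b,h\in\Omega^k$. Then there are $i\le k$, a finite projection $p\in M^\infty$ and unitaries $Z_g\in pM^\infty p$, for $g\in\Omega$, such that
\[\|Z_gZ_h-Z_{gh}\|_2\le Kk^{-1/4}\qquad(g,h,gh\in\Omega),\]
and both $\|p-1\|_2$ and $\|Z_g-w(g^{(i)})\|_2$ are at most $K(\eps+k^{-1/4})$.
\end{prop}

\begin{proof}
Give $\Omega^k$ the uniform probability measure. Define unit vectors in $L^2(\Omega^k\times\Omega^k;L^2(M))$ by
\[\Phi(h)(b,b')=w(bh)w(b'h)^*,\qquad\Psi(b)(h,h')=w(bh)^*w(bh').\]
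The functions $\E[\Phi\mid h_i]-\E\Phi$, for $i\le k$, are mutually orthogonal, so their squared norms sum to at most $1$. The same holds for $\Psi$. Fix $i$ for which both squared norms are at most $2/k$.

Let $\Omega'$ be the product of the other $k-1$ copies of $\Omega$, and let $\mathcal N=M\otimes B(L^2(\Omega'))$ with the trace $\tau\otimes\Tr$. For $g\in\Omega\Omega$, let $V_g\in\mathcal N$ be the integral operator whose kernel at $(b,h)\in\Omega'\times\Omega'$ is $w(g,bh)$, with $g$ in position $i$. Then $\|V_g\|\le1$ and $\|V_g\|_2=1$.

For $a,g,g'\in\Omega$, the kernel of $V_{ga}V_{g'a}^*$ is the restriction of $\E[\Phi\mid h_i=a]$ to the set where $b_i=g$ and $b'_i=g'$. There is a similar formula for $\Psi$. So, up to errors $Kk^{-1/2}$ in $2$-norm,
\[V_{ga}V_{g'a}^*\approx V_gV_{g'}^*,\qquad V_{ag}^*V_{ag'}\approx V_g^*V_{g'}.\]
Put $D_g=V_gV_1^*$ and $P=D_1$. For $g,h,gh\in\Omega$ we get $D_g^*\approx D_{g^{-1}}$ and
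\[D_gD_h=V_g(V_1^*V_h)V_1^*\approx V_gV_g^*V_{gh}V_1^*\approx PD_{gh}.\]
Taking $h=1$ shows that $D_g$ almost commutes with $P$.

By \eqref{coarea}, there is $\lambda\in[1/3,2/3]$ such that $p=1_{(\lambda,\infty)}(P)$ commutes with all $D_g$ up to $Kk^{-1/4}$. Let $Z'_g=(Pp)^{-1}pD_gp$, with the inverse taken in $p\mathcal Np$. Then $\|Z_g'\|\le3$ and $Z_1'=p$. Up to $Kk^{-1/4}$, we have $Z'_gZ'_h\approx Z'_{gh}$ and $Z_g'^*\approx Z'_{g^{-1}}$. In particular $Z_g'^*Z'_g\approx p$. So $Z'_g$ is within $Kk^{-1/4}$ of a unitary $Z_g$ of $p\mathcal Np$, given by polar decomposition.

Let $J,J':L^2(M)\to L^2(\Omega';L^2(M))$ be the isometries given by $(J\zeta)(b)=w(1,b)\zeta$ and $(J'\zeta)(h)=w(1,h)^*\zeta$. For $g\in\Omega$, the kernel of $V_g$ is within $2\eps$ of $w(1,b)w(g^{(i)})w(1,h)$. So $V_g$ is within $2\eps$ of $Jw(g^{(i)})J'^*$. Hence $D_g$ is within $K\eps$ of $Jw(g^{(i)})J^*$, and $P$ is within $K\eps$ of the projection $JJ^*$. By \eqref{cut}, so is $p$. Thus $Z_g$ is within $K(\eps+k^{-1/4})$ of $Jw(g^{(i)})J^*$. Finally, identify $\mathcal N$ with a corner of $M^\infty$ in such a way that $x\mapsto JxJ^*$ is the inclusion of $M$.
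\end{proof}

\subsection{Short derivations in Steinberg groups}
Let $R$ be a finitely presented ring, generated by a finite symmetric set $Y$ of units with $1\in Y$. Write $R=\mathfrak F/(\mathcal P)$, where $\mathfrak F$ is the free algebra on $Y$ and $\mathcal P$ is finite. An element of $\mathfrak F$ has \emph{size at most $\mu$} if it is a sum of at most $\mu$ words, each of length at most $\mu$. We write $r\equiv_\mu r'$ if $r+r'$ is a sum of at most $\mu$ terms $\omega\rho\omega'$, where $\rho\in\mathcal P$ and $\omega,\omega'$ are words of length at most $\mu$.

Let $n\ge3$, and fix a finite presentation of $G=\St_{2n}(R)$ on the generators $x_{ij}(y)$, $y\in Y$. From now on, $K$ may depend on all these data, but not on $M$, $\pi$, $\eta$, $\mu$ or $m$.

\begin{lem}\label{calc}
For every $\eta$-representation $\pi$ of $G$ in $M$, there are unitaries $X_{ij}(r)$, $r\in\mathfrak F$, with $\|X_{ij}(y)-\pi(x_{ij}(y))\|_2\le K\eta$ for $y\in Y$, such that the following holds. If $r,r'$ have size at most $\mu$, the relations \eqref{st} hold for $X$ up to $K\mu^C\eta$. If also $r\equiv_\mu r'$, then $\|X_{ij}(r)-X_{ij}(r')\|_2\le K\mu^C\eta$.
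\end{lem}

\begin{proof}
Any fixed identity of $G$ holds for $\pi$ up to $K\eta$. For $y\in Y$, put $w_{ip}(y)=x_{ip}(y)x_{pi}(y^{-1})x_{ip}(y)$ and $h_{ip}(y)=w_{ip}(y)w_{ip}(1)$. The latter has matrix $\operatorname{diag}(y,y^{-1})$ in the indices $i,p$. It commutes with all generators whose indices avoid $i$ and $p$. For distinct $i,j,p,p'$,
\[h_{ip}(y)x_{ij}(1)h_{ip}(y)^{-1}=x_{ij}(y)=h_{jp'}(y)^{-1}x_{ij}(1)h_{jp'}(y).\]
Extend $h_{ip}$ multiplicatively to words. For a word $\omega=\omega'\omega''$, consider the conjugate of $x_{ij}(1)$ by $h_{ip}(\omega')h_{jp'}(\omega'')^{-1}$. Moving the cut by one letter takes $O(|\omega|)$ of these fixed identities. By moving the cut to either end, we can also change $p$ and $p'$. So the values of $\pi$ on all such words agree up to $K(1+|\omega|)^2\eta$. Let $X_{ij}(\omega)$ be one of these values.

We check \eqref{st} for two words $\omega,\omega'$. If the two pairs of indices differ, each pair has an index which is not in the other. Represent each element by conjugating at that index, with disjoint auxiliary indices; six indices suffice. The two conjugating words commute with each other, and each commutes with the other generator. So the relation reduces to its case $r=r'=1$, using quadratically many fixed identities. For instance, $\gc{X_{ij}(\omega)}{X_{jl}(\omega')}$ is close to the conjugate of $x_{il}(1)$ by $h_{ip}(\omega)h_{lp'}(\omega')^{-1}$, hence to $X_{il}(\omega\omega')$. If the pairs coincide, commutation follows from $X_{ij}(\omega)\approx\gc{X_{il}(\omega)}{X_{lj}(1)}$. Also $X_{ij}(\omega)^2\approx1$.

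For $r\in\mathfrak F$, let $X_{ij}(r)$ be the product of the $X_{ij}(\omega)$ over the words of $r$, in a fixed order. The relations \eqref{st} follow by polynomially many rearrangements. Finally, for $\rho\in\mathcal P$, the element $X_{ij}(\omega\rho\omega')$ is close to the conjugate of $X_{ij}(\rho)$ by $h_{ip}(\omega)h_{jp'}(\omega')^{-1}$, and $\|X_{ij}(\rho)-1\|_2\le K\eta$.
\end{proof}

We now specialize to
\[R=A\otimes\LL_0\otimes\LL_1\otimes\LL_2\otimes\LL_3,\]
where $A$ is finitely presented and generated by finitely many units, and each $\LL_x$ is a copy of $\LL$. For $b\in\LL$, write $b^{(x)}$ for its copy in $\LL_x$, and put $b=b^{(0)}$. Fix $q\ge2$ and $V=\F_2^q$. For $\alpha\in V$ and $x=1,2,3$, define
\[e_\alpha=\sum_i\alpha_it_it_i^*,\qquad u_x=\sum_it_i\,(t_i^*)^{(x)}.\]
Then $u_x$ is a unit, with inverse $\sum_it_i^{(x)}t_i^*$. For $x\neq y$,
\begin{equation}\label{baker}
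u_y^{-1}u_x\in\LL_x\otimes\LL_y,\quad e_\alpha u_1=u_1e_\alpha^{(1)},\quad t_i=u_1t_i^{(1)},\quad t_i^*=(t_i^*)^{(1)}u_1^{-1}.
\end{equation}

Let $Y$ consist of the $u_x^{\pm1}$, together with finite symmetric generating sets of units of the five tensor factors. We call the latter \emph{plain letters}. Choose them so that each $t_i$, $t_i^*$ and $e_\alpha$ is a sum of at most eight letters from $\LL_0$. For each $a\in R$, fix an expression in plain letters, using these short sums where they apply, and denote it again by $a$. Let $a[j]\in\mathfrak F$ be obtained by replacing each letter $b$ from $\LL_0$ by $u_1^jbu_1^{-j}$. For $v=(\alpha_1,\dots,\alpha_m)\in V^m$, put
\[r(a,v)=e_{\alpha_1}[0]\,e_{\alpha_2}[1]\cdots e_{\alpha_m}[m-1]\,a[m].\]

Call an expression, or an identity $\equiv$, \emph{cheap} if it has $\mu\le KC^m$. Here $K$ may also depend on finitely many given elements $a\in R$. It is essential that $C$ does not depend on $q$.

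\begin{lem}\label{cheap}
The expressions $r(a,v)$ are cheap, and so are the following identities.
\begin{enumerate}
\item $r(a,v)$ is additive in $a$ and in each coordinate of $v$.
\item $r(a,v)\,r(a',v')\equiv r(aa',vv')$, where $vv'$ is the pointwise product.
\item If $v$ consists of the standard basis vectors with indices $i_1,\dots,i_m$, then $s=t_{i_1}\cdots t_{i_m}$ and $s^*=t_{i_m}^*\cdots t_{i_1}^*$ satisfy $s^*s\equiv1$ and $sas^*\equiv r(a,v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b$ be a letter from $\LL_0$, and put $b_{j,x}=u_x^jbu_x^{-j}$. We claim that $b_{j,x}\equiv b_{j,y}$ in at most $K3^j$ steps. Let $z$ be the third index. By \eqref{baker}, $u_y^{-1}u_x$ is a fixed expression which commutes with $b_{j,z}$ letter by letter. Therefore
\[b_{j+1,x}\equiv u_xb_{j,z}u_x^{-1}\equiv u_yb_{j,z}u_y^{-1}\equiv b_{j+1,y}.\]
This uses the case $j$ twice, and $K(j+1)$ further steps on words of length at most $K(j+1)$. The claim follows.

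Now $b_{j,1}$ commutes letter by letter with $A$, $\LL_2$ and $\LL_3$, and $b_{j,2}$ does so with $\LL_1$. Hence, for $j\le m$:
\begin{enumerate}
\item[(i)] $b[j]$ commutes cheaply with every plain letter outside $\LL_0$.
\end{enumerate}
The ring $R$ is presented on the plain letters by the relations of the tensor factors and by commutations. So any fixed identity between plain expressions remains cheap after the substitution $a\mapsto a[j]$. Next, \eqref{baker} and (i) give, for $j\geq 1$,
\[e_\alpha b[j]\equiv u_1e_\alpha^{(1)}b[j-1]u_1^{-1}\equiv u_1b[j-1]e_\alpha^{(1)}u_1^{-1}\equiv b[j]e_\alpha.\]
Conjugating by powers of $u_1$, and using (i) for the other letters, we get:
\begin{enumerate}
\item[(ii)] $e_\alpha[i]$ commutes cheaply with $a[j]$ whenever $i<j\le m$.
\end{enumerate}

Statement (1) follows from fixed identities. For (2), rearrange the factors by (ii) and merge those with the same index. For (3), write $a$ as a sum of products of an expression in $\LL_0$ and an expression in the other factors. The latter commutes cheaply with $s$, so we may assume $a\in\LL_0$. If an expression $z$ commutes with $\LL_1$, then \eqref{baker} gives
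\[t_izt_i^*\equiv u_1t_i^{(1)}z(t_i^*)^{(1)}u_1^{-1}\equiv(t_it_i^*)\,u_1zu_1^{-1}.\]
Apply this $m$ times, starting from the inside and using (i).

Each of these derivations uses $O(m^2)$ identities which are fixed, or of type (i) or (ii). Each identity is multiplied by boundedly many factors with at most $K$ terms, and by $O(m)$ factors with at most eight terms. So the total is at most $KC^m$.
\end{proof}

\subsection{The perturbation theorem}

\begin{thm}\label{stab}
Let $A$ be a finitely presented $\F_2$-algebra generated by finitely many units. Let $R=A\otimes\LL^{\otimes4}$, $n\ge3$ and $G=\St_{2n}(R)$, and let $\Lambda<G$ be the image of $\St_n(R)$. There are $K,c>0$ such that for every $\eta$-representation $\pi$ of $G$ in a finite factor $M$, there is a representation $\sigma:\Lambda\to U(pM^\infty p)$ with
\[\|p-1\|_2\le K\eta^c,\qquad\|\sigma(x_{ij}(y))-\pi(x_{ij}(y))\|_2\le K\eta^c\quad(i,j\le n,\ y\in Y).\]
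\end{thm}

\begin{proof}
Changing the finite presentation only affects $K$. We use the presentation above, for an absolute constant $q$ chosen below. Let $m\ge1$ and $k=q^m$. In this proof $\approx$ means equality up to $KC^m\eta^c$ in $2$-norm, with $C,c$ independent of $q$.

Identify $V^{\otimes m}$ with the subsets of $\{1,\dots,q\}^m$. The pure tensors are the product sets, and they are closed under intersection. Let $\Omega\subset G$ be a finite symmetric set containing $1$, the generators, and all initial subwords of the relators. Below, $a$ and $a'$ range over a finite subset of $R$ which depends only on $\Omega$.

By Lemmas \ref{calc} and \ref{cheap}, the map $v\mapsto X_{ij}(r(a,v))$ satisfies the hypotheses of Proposition \ref{multi}, with $KC^m\eta$ in place of $\eta$. So there are homomorphisms $\varphi^a_{ij}:V^{\otimes m}\to U(M)$ with $\varphi^a_{ij}(v)\approx X_{ij}(r(a,v))$ on pure tensors.

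\begin{claim}\label{c4}
For all subsets $I,I'$, with indices as in \eqref{st},
\begin{gather*}
\gc{\varphi^a_{ij}(I)}{\varphi^{a'}_{kl}(I')}\approx1,\qquad\varphi^a_{ij}(I)\varphi^{a'}_{ij}(I)\approx\varphi^{a+a'}_{ij}(I),\\
\gc{\varphi^a_{ij}(I)}{\varphi^{a'}_{jl}(I')}\approx\varphi^{aa'}_{il}(I\cap I').
\end{gather*}
\end{claim}

\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}
For product sets this follows from Lemmas \ref{calc} and \ref{cheap}. We extend it by Lemma \ref{abelian}(3). For the first relation, fix a product set $I$ and compare the homomorphism $\varphi^{a'}_{kl}$ with its conjugate by $\varphi^a_{ij}(I)$. Then fix an arbitrary $I'$ and exchange the roles. By the first relation, $\varphi^a_{ij}\varphi^{a'}_{ij}$ is an approximate homomorphism, and the second relation follows.

For the third, write $\alpha=\varphi^a_{ij}(I)$, $\beta=\varphi^{a'}_{jl}(I')$ and $\gamma=\varphi^{aa'}_{il}(I\cap I')$. These are involutions. For a fixed product set $I$, both $\alpha\beta\alpha$ and $\gamma\beta$ are approximate homomorphisms in $I'$, so they are close for all $I'$. For a fixed $I'$, compare $\beta\alpha\beta$ and $\alpha\gamma$ as functions of $I$.
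\end{proof}

For each $g\in\Omega\Omega$, fix a word in the $x_{ij}(a)$ representing $g$. Take the empty word for $1$, and a single letter for each generator. Let $w_g(I)$ be the value of this word under $x_{ij}(a)\mapsto\varphi^a_{ij}(I)$. For $b\in(\Omega\Omega)^k$, define
\[w(b)=\prod_gw_g\big(b^{-1}(g)\big),\]
in a fixed order. Given $b,h\in\Omega^k$, partition the cube into the sets $I_{(g,g')}=b^{-1}(g)\cap h^{-1}(g')$. Since the $\varphi^a_{ij}$ are homomorphisms, $w(b)w(h)w(bh)^{-1}$ is the value of one fixed word under
\[x^{(p)}_{ij}(a)\mapsto\varphi^a_{ij}(I_p)\qquad(p\in\Omega\times\Omega).\]
This word is trivial in $G^{\Omega\times\Omega}$. It therefore follows from a fixed finite number of the relations \eqref{st} and \eqref{prod}. The ring elements occurring in this derivation determine the finite set of $a$'s used above. As the $I_p$ are disjoint, all these relations hold approximately, by Claim \ref{c4}. Hence $w(bh)\approx w(b)w(h)$.

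Proposition \ref{rep} now gives a point of the cube, a projection $p$ and unitaries $Z_g$. Let $v$ be the pure tensor corresponding to this point. By the choice of $\Omega$, the assignment $\pi'(x_{ij}(y))=Z_{x_{ij}(y)}$ satisfies every relator of $G$ up to $Kk^{-1/4}$. Moreover, $\pi'(x_{ij}(y))$ is within $KC^m\eta^c+Kk^{-1/4}$ of $\varphi^y_{ij}(v)$.

Take $s,s^*$ from Lemma \ref{cheap}(3). Let $U\in U(M)$ be the value of the word $T(s)$ under $x_{ij}(r)\mapsto X_{ij}(r)$. By Lemma \ref{calc} and the derivation of \eqref{conj}, for $i,j\le n$,
\[\varphi^y_{ij}(v)\approx X_{ij}(r(y,v))\approx X_{ij}(sys^*)\approx U\pi(x_{ij}(y))U^*.\]
Extend $U$ by the identity to a unitary of $M^\infty$, and replace $\pi'$ and $p$ by their conjugates under $U^*$.

We now fix the absolute constants $C,c$ obtained so far, with $C>1$ and $c\le1$. Choose $q$ with $12\log C/\log q\le c/2$, and choose $m$ minimal with $k\ge\eta^{-12}$. Then $k^{-1/4}\le\eta^3$ and $C^m\eta^c\le C\eta^{c/2}$. So there is $\eta_0>0$, independent of $M$, such that the following holds for $0<\eta\le\eta_0$:
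\begin{quote}
there is an $\eta^2$-representation $\pi'$ of $G$ in a corner $pM^\infty p$, such that $\|p-1\|_2\le\eta^{c/4}$ and $\pi'$ is within $\eta^{c/4}$ of $\pi$ on the generators of $\Lambda$.
\end{quote}

We iterate this statement, identifying $(pM^\infty p)^\infty$ with $M^\infty$ at each step. This gives $\eta^{2^j}$-representations $\pi_j$ of $G$ in corners $p_jM^\infty p_j$. If $\eta_0$ is small enough, all $\Tr(p_j)$ lie in $[1/2,2]$. Then $(p_j)$ is Cauchy in $2$-norm, and so is $(\pi_j(x))$ for each generator $x$ of $\Lambda$. The total displacement is at most $K\eta^{c/4}$. A word in these generators which is trivial in $G$ is a fixed product of conjugates of relators, so it is trivial in the limit. The limit is therefore a representation $\sigma$ of $\Lambda$. For $\eta>\eta_0$, enlarge $K$ and take $\sigma$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
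The group $\Gamma*\mathbb Z$ is generated by finitely many elements of infinite order. Adjoin stable letters conjugating each of them to its square. This gives a finitely presented group $\Gamma_1$ whose commutator subgroup contains $\Gamma$. Put $A=\F_2[\Gamma_1]$. By Whitehead's lemma, $g\mapsto\operatorname{diag}(g,1,1)$ embeds $\Gamma$ into $\EL_3(A)$. By Lemma \ref{char}(1), it lifts to a homomorphism $\Gamma\to\St_6(A\otimes\LL)$. Now apply Theorem \ref{stab} with $n=6$. The resulting map $\Gamma\to\Lambda<G$ is injective, as one sees on matrices.
\end{proof}

\subsection{Lifting and conjugating embeddings}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $\ell\ge3$ and $d\ge1$. Let $A=B^{\otimes(d+1)}$, which is simple, and let $R=A\otimes\LL^{\otimes4}\subset B^{\otimes(d+5)}$. Take $n=2(\ell+3)$ in Theorem \ref{stab}. Compose $G\to\EL_{2n}(R)\subset\cG$ with $\alpha$, and lift the generators to sequences of unitaries. This gives $\eta_\nu$-representations of $G$ in $M_\nu$, with $\eta_\nu\to0$ along $\cU$. By Theorem \ref{stab}, there are representations $\sigma_\nu$ of $\Lambda$ in corners of $M_\nu^\infty$ which converge to $\alpha$ on each element of $\Lambda$.

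Restrict $\sigma_\nu$ along $\St_n(A\otimes\LL)\to\Lambda$. By Lemma \ref{char}, it gives a representation of $\Gamma=\EL_{\ell+1}(A)$ whose normalized trace is a constant $\lambda_\nu$ off the identity. Since $\alpha$ preserves the trace, $\lambda_\nu\to0$. The algebra $\sigma_\nu(\Gamma)''$ is determined by this trace. It is $L(\Gamma)$, plus a one dimensional summand of relative trace $\lambda_\nu$ on which $\Gamma$ acts trivially. Removing that summand leaves embeddings of $L(\Gamma)$ which still converge to $\alpha$ on $\Gamma$.

Precompose with the embedding $N\to L(\Gamma)$ given by Lemma \ref{fold}. We obtain embeddings of $N$ which converge to $\alpha$ on $\EL_\ell(B^{\otimes d})$. These subgroups exhaust $\cG$. A diagonal argument gives embeddings $\alpha_\nu$ converging to $\alpha$ on all of $\cG$, hence on $N$ by density.

Now suppose that the $M_\nu$ are separable and McDuff. Each finite subset of $M_\nu\cong M_\nu\bar\otimes\cR^{\bar\otimes\infty}$ almost lies in a finite subproduct. So we can write $M_\nu=P_\nu\bar\otimes\cR$ with $\alpha(N)\subset\prod_\cU P_\nu$. Lift $\alpha$ to embeddings $\alpha_\nu:N\to p_\nu P_\nu^\infty p_\nu$. Choose projections $z_\nu\in\cR^\infty$ of trace $1/\Tr(p_\nu)$, comparable with $1$. Then $x\mapsto\alpha_\nu(x)\otimes z_\nu$ is still a lift of $\alpha$. Its unit has trace $1$ and tends to $1$ in $2$-norm. Conjugating by partial isometries which tend to $1$, we obtain unital embeddings into $M_\nu$.
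\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We saw in Section \ref{group} that $N$ is a non amenable II$_1$ factor. Let $M$ be e.c. Then $M\bar\otimes N$ embeds into an ultrapower of $M$. Since $N$ is separable, it embeds into $M^\cU$.

Let $\alpha,\beta:N\to M^\cU$ be embeddings. Their images lie in the ultrapower of a separable e.c.\ subfactor, so we may assume that $M$ is separable and McDuff. By Theorem \ref{B}, they lift to embeddings $\alpha_\nu,\beta_\nu:N\to M$. For each $\nu$, these are conjugate by a unitary in the HNN extension of $M$ along $\beta_\nu\circ\alpha_\nu^{-1}$ (see \cite[Section 3]{FV} and \cite[Section 3.1]{GKPT}).

Enumerate $\cG$ as $g_1,g_2,\dots$. Since $M$ is e.c., there is a unitary $w_\nu\in M$ with
\[\|w_\nu\alpha_\nu(u_{g_j})w_\nu^*-\beta_\nu(u_{g_j})\|_2\le1/\nu\qquad(j\le\nu).\]
The unitary $(w_\nu)\in M^\cU$ conjugates $\alpha$ to $\beta$.
\end{proof}

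\begin{proof}[Proof of Corollary \ref{Cor}]
(1) This is Theorem \ref{B}, since $N$ is McDuff.

(2) Let $x$ be a generating tuple, and let $y_\nu$ be uniformly bounded tuples whose laws converge to that of $x$. Realize each $y_\nu$ in a separable McDuff factor $M_\nu$. For any $\cU$, the map $x\mapsto(y_\nu)$ extends to an embedding of $N$ into $\prod_\cU M_\nu$. The Wasserstein distance between the laws of $x$ and $y_\nu$ is at most $\|\alpha_\nu(x)-y_\nu\|_2$. So it tends to $0$ along every $\cU$.

(3) Apply Theorems \ref{A} and \ref{B} to a separable e.c.\ subfactor to get the first assertion. For the second, Haagerup's property passes to amplifications, and a factor with this property cannot contain the diffuse property (T) algebra $L(\EL_3(B))\subset N$ \cite{CJ}.
\end{proof}

\end{document}
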